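# Same-set hitting in correlated product spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a distribution on $\Omega^k$ with equal marginals and positive mass on every constant tuple. We prove that if $A\subseteq\Omega^n$ has measure at least $\alpha$, then all $k$ rows of a sample from $\mu^n$ lie in $A$ with probability at least $\delta(\mu,\alpha)>0$, independently of $n$. This answers a question of Hązła, Holenstein and Mossel. In particular, a dense subset of $\mathbb F_p^n$ contains a positive proportion of the $k$-term progressions with difference in $\{0,1\}^n$, which was open even for $k=3$. The main step shows that a $k$-wise correlation is a bounded holomorphic function of the underlying distribution, uniformly in $n$, when the marginals are held fixed.

## 1. Introduction

Fix $k\ge2$ and finite sets $\Omega_1,\dots,\Omega_k$. For a distribution $\mu$ on $\Omega_1\times\dots\times\Omega_k$, a sample from $\mu^n$ is a matrix with $n$ independent columns of law $\mu$. Denote its rows by $x_i\in\Omega_i^n$. For functions $f_i:\Omega_i^n\to\mathbb C$, put
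$$\Lambda_\mu(f_1,\dots,f_k)=\mathbb E_{x\sim\mu^n}\prod_{i=1}^k f_i(x_i).$$

Suppose that all the marginals of $\mu$ equal one distribution $\pi$ with support $\Omega$. Hązła, Holenstein and Mossel [HHM] call $\mu$ *same-set hitting* if for every $\alpha>0$ there is $\delta>0$ such that, for all $n$ and all $f:\Omega^n\to[0,1]$,
$$\mathbb E_{\pi^n}f\ge\alpha\quad\Longrightarrow\quad\Lambda_\mu(f,\dots,f)\ge\delta .$$
Taking $n=1$ shows that this requires $\mu(a,\dots,a)>0$ for every $a\in\Omega$. They asked whether this condition is sufficient.

### Previous results

Same-set hitting was known in the following cases.

* Distributions of full support, by reverse hypercontractivity [MOS].
* Uniform arithmetic progressions and related linear patterns, by removal lemmas (see the references in [HHM]).
* The case $k=2$, distributions generated by Markov chains, and distributions in which each entry has maximal correlation less than $1$ with the tuple of all the others [HHM].
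* The case $k=3$ when $\mu$ has no $\mathbb Z$-embedding, by a recent theorem of Bhangale, Khot, Liu and Minzer [BKLM2]. A $\mathbb Z$-embedding is a triple of maps $\sigma_i:\Omega\to\mathbb Z$, not all constant, with $\sum_i\sigma_i(a_i)=0$ on the support of $\mu$.

The last theorem counts three-term progressions in $\mathbb F_p^n$ with difference in $\{0,1,2\}^n$, with bounds that are at best of tower type. Differences in $\{0,1\}^n$ are left open in [BKLM2]. For $p=3$ this is the uniform distribution on $\{000,111,222,012,120,201\}$, already singled out in [HHM]. Hązła [H] treated these progressions for symmetric sets.

### New results

**Theorem 1.** For every $k\ge 2$, a distribution $\mu$ on $\Omega^k$ whose marginals are equal and have support $\Omega$ is same-set hitting if and only if $\mu(a,\dots,a)>0$ for all $a\in\Omega$.

**Corollary 2.** Let $Z$ be a finite abelian group, $0\in S\subseteq Z$, $k\ge2$ and $\alpha>0$. There is $\delta>0$ such that, for all $n$, every $A\subseteq Z^n$ of density at least $\alpha$ satisfies
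$$\Pr_{x\in Z^n,\ d\in S^n}\big[x,\ x+d,\ \dots,\ x+(k-1)d\in A\big]\ge\delta .$$

Both follow from a comparison theorem for $k$ different functions. A *combinatorial line* in $[k]^D$ is a set $\{w(1),\dots,w(k)\}$, where $w\in([k]\cup\{*\})^D$ has at least one star and $w(i)$ replaces every star by $i$. The density Hales–Jewett theorem [FK, P] states that for every $\varepsilon\in(0,1]$ there is $D=D_k(\varepsilon)$ such that every subset of $[k]^D$ of density at least $\varepsilon$ contains a line.

**Theorem 3.** Let $\mu,\nu$ be distributions on $\Omega_1\times\dots\times\Omega_k$ with the same $i$-th marginal for each $i$, and with $\operatorname{supp}\nu\subseteq\operatorname{supp}\mu$. There is $C=C(\mu,\nu)$ such that for all $n$, all $\varepsilon\in(0,1]$ and all $f_i:\Omega_i^n\to[0,1]$,
$$\Lambda_\nu(f_1,\dots,f_k)\ge\varepsilon\quad\Longrightarrow\quad\Lambda_\mu(f_1,\dots,f_k)\ge\exp\big(-\exp(C\,D_k(\varepsilon/2))\big).$$
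If the two supports are equal, the lower bound improves to $\exp(-C\varepsilon^{-k})$.

Both hypotheses are necessary for any bound independent of $n$. For the supports, take $n=1$. For the marginals, use the law of large numbers.

For $k=3$, it is proved in [BKLM1] that density $(\log\log\log\log D)^{-c}$ forces a line in $[3]^D$ for large $D$. So for $k=3$ and small $\alpha$, our $1/\delta$ is at most a sixfold exponential of $\alpha^{-O(1)}$. This also improves the bound in the cases covered by [BKLM2].

The main ingredient is the following theorem.

**Theorem 4.** Let $\mu_0,\mu_1$ have the same $i$-th marginal for each $i$, and put $\mu_t=(1-t)\mu_0+t\mu_1$. There are $C>0$ and $c_0\in(0,1]$, depending only on $\mu_0,\mu_1$, with the following property. For all $n$ and all functions with $|f_i|\le1$, the polynomial $\Phi(t)=\Lambda_{\mu_t}(f_1,\dots,f_k)$ satisfies
$$|\Phi^{(d)}(t)|\le\left(\frac{Cd}{\min(t,1-t)}\right)^d\qquad(0<t<1,\ d\ge1).$$
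Moreover, $|\Phi(z)|\le2$ for every complex $z$ such that $|z-t|\le c_0\min(t,1-t)$ for some $t\in(0,1)$.

### Method and credits

Theorem 4 has a two-function parallel in the analysis of AND testing by Filmus, Lifshitz, Minzer and Mossel [FLMM]. They decouple a problem about one function into a problem about several, each on its own product measure. They then use the exponential damping of high Fourier levels by the one-sided noise operator $\mathrm T$ between those measures, an observation they credit to Lifshitz:
$$\langle \mathrm Tf,g\rangle=\sum_S r^{|S|}\hat f(S)\hat g(S),\qquad 0<r<1 .$$
Changing the coupling of the two measures changes only $r$. The correlation is therefore a bounded holomorphic function of the coupling, uniformly in $n$. This formulation needs no Fourier basis, and Theorem 4 extends it to every $k$. In a step resembling their decoupling, Section 5 passes to $k$ different sets even when it starts with one.

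The proof has four steps.

1. We construct a word in a free group that each of $k$ players sees as trivial, but that has nonzero weight (Section 2). Such words were studied for entangled XOR games in [BHKN, BH]. Correcting one projection at a time by commutators is standard for subdirect products [BrM]. Our construction combines this with iterated substitution and needs no connectivity assumption.
2. Such a word yields exponential decay by repeated Cauchy–Schwarz (Section 3). This implication, and its use of gluing and reading sequences, is due to Braverman and Minzer [BM]. We include a proof because we need integer weights and varying phases.
3. Exponential decay gives Theorem 4, by sampling and a Marchaud-type identity (Section 4).
4. One zero of a nonnegative correlation would force another correlation to have too many zeros (Section 5). The idea of multiplying zeros is suggested by the Frankl–Rödl theorem [FR] and by the proof of strict positivity for holomorphic positive semigroups [MR].

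Apart from textbook facts, the proofs use only the density Hales–Jewett theorem as a black box.

## 2. A word that every player sees as trivial

Let $G$ be a finite group and $\chi:G\to\{\pm1\}$ a surjective homomorphism. Call a subgroup $K$ *odd* if $K\not\subseteq\ker\chi$.

Let $F$ be the free group on symbols $[g]$, $g\in G$, and let $F_K$ be the free group on the left cosets $G/K$. Define homomorphisms
$$\pi_K:F\to F_K,\quad [g]\mapsto gK,\qquad\qquad \deg:F\to\mathbb Z,\quad[g]\mapsto\chi(g).$$
We write $B^{(d)}$ for the $d$-th derived subgroup of a group $B$.

**Lemma 5.** There is $w\in F$ with $\deg w\ne0$ and $\pi_K(w)=1$ for every odd subgroup $K$.

**Proof.** *Substitutions.* For $v\in G$, let $R_v$ be the automorphism $[g]\mapsto[gv]$ of $F$. For $w\in F$, define an endomorphism $\varphi_w$ of $F$ by $\varphi_w([v])=R_v(w)$. Since $\deg R_v(w)=\chi(v)\deg w$, we have
$$\deg\varphi_w(u)=\deg w\cdot\deg u .$$
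The map $\pi_KR_v$ depends only on the coset $vK$. Hence $\varphi_w$ descends to an endomorphism $\varphi_{w,K}$ of $F_K$ satisfying $\pi_K\varphi_w=\varphi_{w,K}\pi_K$.

*Words deep in the derived series.* Let $a=\prod_{g\in G}[g]^{\chi(g)}$, in any order, so that $\deg a=|G|$. If $K$ is odd, the exponent sum of the generator $hK$ in $\pi_KR_v(a)$ is
$$\chi(v)\sum_{x\in hK}\chi(x)=0 .$$
So $\varphi_{a,K}(F_K)\subseteq F_K^{(1)}$, and by iteration $\varphi_{a,K}^d(F_K)\subseteq F_K^{(d)}$. Let $d$ be the number of subgroups of $G$, and put $a_d=\varphi_a^d([1])$. Then
$$\deg a_d=|G|^d,\qquad \pi_K(a_d)\in F_K^{(d)}\quad\text{for every odd }K. \tag{1}$$

*Induction.* We prove by downward induction on $m$ that some $w$ of nonzero degree has $\pi_H(w)=1$ for all odd $H$ with $|H|>m$. For $m=|G|$, take $w=[1]$. The case $m=0$ is the lemma.

Suppose $w$ works for some $m\ge1$, and put $u=\varphi_w(a_d)$. Then $\deg u\ne0$.

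Let $H$ be odd with $|H|>m$. The map $\pi_HR_v$ factors through $\pi_{vHv^{-1}}$, and $vHv^{-1}$ is odd and has the same order as $H$. So $\pi_HR_v(w)=1$ for every $v$. Thus $\pi_H\varphi_w$ is trivial, and in particular $\pi_H(u)=1$.

Now let $K$ be odd with $|K|=m$, and define
$$B=\bigcap_{H\supsetneq K}\ker(F_K\to F_H),$$
with $B=F_K$ if $K=G$. Every subgroup $H\supsetneq K$ is odd and has order greater than $m$. The previous paragraph therefore gives $\varphi_{w,K}(F_K)\subseteq B$. By (1),
$$\pi_K(u)\in B^{(d)}. \tag{2}$$

List the odd subgroups of order at least $m$, other than $K$, as $H_1,\dots,H_s$. Then $s+1\le d$, and no $H_j$ is contained in $K$. Put $N_j=\ker\pi_{H_j}$. This is the normal closure of the elements $[g]^{-1}[gh]$ with $g\in G$ and $h\in H_j$. Consequently
$$\pi_K(N_j)=\ker\big(F_K\to F_{\langle K,H_j\rangle}\big)\supseteq B .$$

Define normal subgroups $M_0=F^{(1)}$ and $M_j=[M_{j-1},N_j]$. Induction on $j$ gives
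$$M_j\subseteq F^{(1)}\cap N_1\cap\dots\cap N_j,\qquad \pi_K(M_j)\supseteq B^{(j+1)} .$$
By (2), there is $u_K\in M_s$ with $\pi_K(u_K)=\pi_K(u)$. It has degree zero and is killed by every $\pi_{H_j}$.

Finally, put $w'=u\prod_Ku_K^{-1}$, where the product runs over the odd subgroups of order $m$. Then $\deg w'=\deg u\ne0$, and $\pi_H(w')=1$ for every odd $H$ with $|H|\ge m$. So $w'$ works for $m-1$. ∎

## 3. From words to exponential decay

A *system* consists of

* a finite set $Q$ with a distribution $\lambda$ of full support;
* a finite, possibly empty, family of maps $(v_i)_{i\in I}$ defined on $Q$, called *views*;
* a weight $\tau:Q\to\mathbb Z$.

For $\theta\in\mathbb R^N$, its *bias* is
$$\operatorname{bias}(\theta)=\sup_{|f_i|\le1}\left|\mathbb E_{q\sim\lambda^N}\ e^{\mathrm i\sum_j\theta_j\tau(q_j)}\prod_{i\in I}f_i\big(v_i(q_1),\dots,v_i(q_N)\big)\right| .$$

A *certificate* (an ordered contradiction, in the language of [BM]) is a sequence $q_1,\dots,q_L\in Q$ with signs $s_1,\dots,s_L\in\{\pm1\}$ such that

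* $\sum_js_j=0$ and $\sum_js_j\tau(q_j)\ne0$;
* for every $i\in I$, the word $v_i(q_1)^{s_1}\cdots v_i(q_L)^{s_L}$ is trivial in the free group on the range of $v_i$.

**Lemma 6** (after Braverman and Minzer). If a system has a certificate, then there are an integer $M\ge1$ and a constant $c>0$ such that, for all $N$ and all $\theta\in\mathbb R^N$,
$$\operatorname{bias}(\theta)\le\exp\Big(-c\sum_{j=1}^N\sin^2(M\theta_j/2)\Big).$$

**Proof.** *Gluing.* For $J\subseteq I$, define a new system as follows.

* Its ground set is $Q'=\{(q,q'):v_i(q)=v_i(q')\text{ for all }i\in J\}$.
* Its distribution is that of two samples from $\lambda$ that are conditionally independent given their common values of $(v_i)_{i\in J}$.
* For each $i\notin J$, it has a left view $v_i(q)$ and a right view $v_i(q')$.
* Its weight is $\tau(q)-\tau(q')$.

Condition on the views in $J$ in all $N$ coordinates and apply Cauchy–Schwarz. This removes the functions $f_i$ with $i\in J$ and gives
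$$\operatorname{bias}(\theta)^2\le\operatorname{bias}'(\theta), \tag{3}$$
where $\operatorname{bias}'$ is the bias of the new system. We show that finitely many gluings remove all the views while preserving a certificate.

*Reading sequences.* Read a word from left to right, keeping a stack of positions. At position $j$, pop the top position if it carries the same letter as $j$ with the opposite sign. Otherwise push $j$. The *reading sequence* $\rho\in\{0,1\}^L$ records $1$ for a push and $0$ for a pop.

At each time, the positions on the stack are determined by the reading sequence so far, and they spell the reduced form of the prefix. For a trivial word the stack ends empty. Pairing each pop with the position that it removes then gives a noncrossing perfect matching of $[L]$.

Let $\rho$ be the lexicographically largest reading sequence among the words of the views. Glue along the set $J$ of views whose reading sequence is $\rho$. Put $m(j)=j$ if $\rho_j=1$, and otherwise let $m(j)$ be the partner of $j$ in the matching of $\rho$. Consider the pairs
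$$(q_j,q_{m(j)})\quad\text{with signs }s_j\qquad(1\le j\le L).$$

These pairs lie in $Q'$, since every view in $J$ has equal letters at matched positions. The left words are unchanged. At matched positions the second components are equal and the signs are opposite. Hence all the right words are trivial, and $\sum_js_j\tau(q_{m(j)})=0$. So the pairs form a certificate of the same length.

*Every new reading sequence is smaller than $\rho$.* This is clear for the left views. Fix $i\notin J$. Let $\sigma<\rho$ be its old reading sequence, and let $\sigma'$ be the reading sequence of its right view.

If $\sigma'$ agrees with $\rho$ before a position $\ell$ and $\rho_\ell=0$, then the top of the stack is $m(\ell)$, and so $\sigma'_\ell=0$. Therefore $\sigma'\le\rho$.

Let $j$ be the first position where $\sigma$ and $\rho$ differ, so that $\sigma_j=0$ and $\rho_j=1$. Let $h$ be the top of their common stack just before $j$. Then $v_i(q_h)=v_i(q_j)$ and $s_h=-s_j$. Both $h$ and $j$ are pushes of $\rho$, so $m(h)=h$ and $m(j)=j$. If $\sigma'$ agrees with $\rho$ before $j$, it must therefore pop at $j$. Hence $\sigma'\ne\rho$, and so $\sigma'<\rho$.

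*Conclusion.* After some number $r\le2^L$ of gluings we reach a system with a certificate and no views. Its weight $T$ is nonconstant, because the signs sum to zero and the signed sum of the weights does not. Let $M\ge1$ be a difference of two values of $T$. With $T'$ an independent copy of $T$, there is $c'>0$ such that for every real $\vartheta$,
$$|\mathbb Ee^{\mathrm i\vartheta T}|^2=\mathbb E\cos\big(\vartheta(T-T')\big)\le1-c'\sin^2(M\vartheta/2).$$
By (3), $\operatorname{bias}(\theta)^{2^r}\le\prod_j|\mathbb Ee^{\mathrm i\theta_jT}|$, and the lemma follows. ∎

## 4. Proof of Theorem 4

Let $\mu_0,\mu_1$ and $\Phi$ be as in Theorem 4. Constants in this section depend only on $\mu_0$ and $\mu_1$.

**Lemma 7.** There are an integer $M\ge1$ and a constant $c>0$ such that, whenever $a,h_1,\dots,h_N\ge0$, $a+\sum_jh_j\le1$ and $\theta\in\mathbb R^N$,
$$\left|\mathbb E_{b\in\{0,1\}^N}\ e^{\mathrm i\sum_j\theta_jb_j}\,\Phi\Big(a+\sum_jh_jb_j\Big)\right|\le\exp\Big(-c\sum_j\sin^2(M\theta_j/2)\Big).$$

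**Proof.** *A group model.* The pairs of distributions with matching marginals form a polytope with rational vertices. Write $(\mu_0,\mu_1)$ as a convex combination $\sum_{\ell=1}^R\alpha_\ell(\mu_0^\ell,\mu_1^\ell)$ of rational pairs in this polytope, with common denominator $L$.

Let $V=\{0,1\}\times[R]\times[L]$. Choose $p:V\to\Omega_1\times\dots\times\Omega_k$ so that the list $p(b,\ell,1),\dots,p(b,\ell,L)$ has empirical distribution $\mu_b^\ell$. For each $i$, equality of the $i$-th marginals gives an involution $r_i$ of $V$ that flips $b$, preserves $\ell$, and preserves the $i$-th entry of $p$.

Let $G$ be the group generated by $r_1,\dots,r_k$, acting on $V$ on the right. Each $g\in G$ either preserves $b$ everywhere or flips it everywhere. Set $\tau(g)=0$ or $1$ accordingly. Then $\chi=(-1)^\tau$ is a surjective homomorphism, and each $K_i=\langle r_i\rangle$ is odd.

Choose $v=(0,\ell,j)$ at random, with $\ell\sim\alpha$ and $j$ uniform, and put $Y(g)=p(vg)$. The random map $Y$ has two properties:

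* for each fixed $g$, the law of $Y(g)$ is $\mu_{\tau(g)}$;
* for each outcome of $Y$, the $i$-th entry of $Y(g)$ depends only on $gK_i$.

Consider the system on $G$ with the uniform distribution, the views $g\mapsto gK_i$ and the weight $\tau$. The word $w$ of Lemma 5 is a certificate for it. Indeed, its signs sum to zero because $\pi_G(w)=1$, and its signed sum of weights is then $-\frac12\deg w\ne0$. Take $M$ and $c$ from Lemma 6.

*Sampling.* Given $g_1,\dots,g_N\in G$, generate $n$ independent columns. Each column is

* $Y(g_j)$ for a fresh copy of $Y$, with probability $h_j$, for $1\le j\le N$;
* a sample from $\mu_1$, with probability $a$;
* a sample from $\mu_0$, with the remaining probability.

The columns have law $\mu_t$ with $t=a+\sum_jh_j\tau(g_j)$. Once the random choices are fixed, row $i$ depends only on $(g_1K_i,\dots,g_NK_i)$. Therefore $\Phi(a+\sum_jh_j\tau(g_j))$ is an average of products of the kind appearing in the definition of bias. Since $\tau(g)$ is a uniform bit for uniform $g$, Lemma 6 gives the claim. ∎

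Write $\Delta_h\Phi(t)=\Phi(t+h)-\Phi(t)$. Fix $t\in(0,1)$ and put $\eta=\min(t,1-t)$.

**Lemma 8.** There is a constant $C_1$ such that, if $r\ge1$ and $0<\delta_1,\dots,\delta_r\le\eta/((M+4)r)$, then
$$|\Delta_{\delta_1}\cdots\Delta_{\delta_r}\Phi(t)|\le\prod_{\ell=1}^r\left(\frac{C_1r\delta_\ell}{\eta}\right)^{1/2}.$$

**Proof.** Let $N_\ell$ be the largest integer at most $\eta/(r\delta_\ell)$ that has the same parity as $M$. Then $N_\ell\ge M$ and $N_\ell\ge\eta/(2r\delta_\ell)$. Put $m_\ell=(N_\ell-M)/2$, and let $S_\ell\sim\mathrm{Bin}(N_\ell,1/2)$ be independent. By symmetry and Stirling's formula,
$$\beta_\ell:=\Pr[S_\ell=m_\ell]=\Pr[S_\ell=m_\ell+M]\ge c'N_\ell^{-1/2}.$$

Define
$$\phi(s)=\Phi\Big(t+\sum_\ell\frac{\delta_\ell}{M}(s_\ell-m_\ell)\Big),\qquad \widehat\phi(\theta)=\mathbb E\,e^{\mathrm i\sum_\ell\theta_\ell S_\ell}\phi(S).$$
Since $\sum_\ell\delta_\ell N_\ell\le\eta$, the argument of $\Phi$ lies in $[0,1]$ for every possible value of $S$. Writing each $S_\ell$ as a sum of $N_\ell$ bits, Lemma 7 gives
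$$|\widehat\phi(\theta)|\le\prod_\ell\exp\big(-cN_\ell\sin^2(M\theta_\ell/2)\big).$$

Fourier inversion at the $2^r$ points with $s_\ell\in\{m_\ell,m_\ell+M\}$ gives
$$\Delta_{\delta_1}\cdots\Delta_{\delta_r}\Phi(t)=\int_{[0,2\pi]^r}\widehat\phi(\theta)\prod_\ell\frac{e^{-\mathrm im_\ell\theta_\ell}\,(e^{-\mathrm iM\theta_\ell}-1)}{2\pi\beta_\ell}\,d\theta .$$
We have $|e^{-\mathrm iM\vartheta}-1|=2|\sin(M\vartheta/2)|$, and
$$\int_0^{2\pi}|\sin(M\vartheta/2)|\,e^{-cN\sin^2(M\vartheta/2)}\,d\vartheta=4\int_0^{\pi/2}\sin u\;e^{-cN\sin^2u}\,du=O(1/N).$$
So the $\ell$-th variable contributes a factor $O(1/(\beta_\ell N_\ell))=O(N_\ell^{-1/2})$, as required. ∎

**Proof of Theorem 4.** Put $E_h=(\Delta_h-\frac12\Delta_h^2)/h$. From $\Delta_{2h}=2\Delta_h+\Delta_h^2$ we obtain
$$E_h-E_{2h}=\frac{\Delta_h^3+\frac14\Delta_h^4}{h}.$$

Fix $d\ge1$, and let $h_0=\eta/(4(M+4)d)$ and $h_j=2^{-j}h_0$. On the finite-dimensional space of polynomials of degree at most $n$, the operator $E_h$ tends to $d/dt$ as $h\to0$. Hence on that space
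$$\frac d{dt}=\frac{\Delta_{h_0}-\frac12\Delta_{h_0}^2}{h_0}+\sum_{j\ge1}\frac{\Delta_{h_j}^3+\frac14\Delta_{h_j}^4}{h_j},$$
and the series converges absolutely.

Expand the $d$-th power of this identity. Each term is a product of $r\le4d$ differences with steps at most $h_0$, so Lemma 8 applies to it. Each factor $\Delta_{h_j}$ contributes at most $A2^{-j/2}$, where $A=(C_1/(M+4))^{1/2}$. Thus
$$|\Phi^{(d)}(t)|\le h_0^{-d}\Big(A+A^2+\sum_{j\ge1}\big(A^32^{-j/2}+A^42^{-j}\big)\Big)^d\le(Cd/\eta)^d .$$

Finally, $|\Phi(t)|\le1$ and $d^d\le e^dd!$. Taylor expansion at $t$ therefore gives $|\Phi(z)|\le2$ whenever $|z-t|\le\eta/(2eC)$. ∎

## 5. Propagation of positivity

Analyticity alone does not exclude isolated zeros. The next proposition excludes them for nonnegative functions.

**Proposition 9.** Let $\mu_0,\mu_1$ and $\Phi$ be as in Theorem 4, with every $f_i$ taking values in $[0,1]$. Let $\eta\in(0,\frac12]$, $\varepsilon\in(0,1]$ and $t_0,t_1\in[\eta,1-\eta]$. If $\Phi(t_1)\ge\varepsilon$, then
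$$\Phi(t_0)\ge\exp\big(-e^{C/\eta}\varepsilon^{-k}\big),$$
where $C$ depends only on $\mu_0,\mu_1$.

Put
$$J=[\eta/4,\,1-\eta/4],\qquad\rho=c_0\eta/4,\qquad\kappa=e^{-2/\rho}.$$
Let $U\subseteq\mathbb C$ be the open $\rho$-neighbourhood of $J$. It is convex and has diameter at most $2$. Every polynomial covered by Theorem 4 is bounded by $2$ on $U$.

**Lemma 10.** Let $H$ be holomorphic on $U$ with $|H|\le2$. Suppose that $|H(s_j)|\le\delta$ at points $s_1,\dots,s_Z\in J$ whose pairwise distances are at least $\xi\in(0,1]$. Then
$$|H(t_1)|\le2e^{-\kappa Z}+\delta(4/\xi)^Z .$$

**Proof.** Let $\psi$ map $U$ conformally onto the unit disc, with $\psi(t_1)=0$. For $s\in J$, the Schwarz–Pick lemma on the disc of radius $\rho$ about $s$ gives
$$\frac{|\psi'(s)|}{1-|\psi(s)|^2}\le\frac1\rho .$$
Integrating along $J$, we get $|\psi(s_j)|\le\tanh(1/\rho)\le1-\kappa\le e^{-\kappa}$.

Let $P$ be the Lagrange interpolant of $H$ at the points $s_j$. On $U$ we have $|P|\le B:=\delta Z(2/\xi)^{Z-1}$. The function $H-P$ vanishes at every $s_j$, so Jensen's inequality for $(H-P)\circ\psi^{-1}$ gives
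$$|H(t_1)-P(t_1)|\le(2+B)\prod_j|\psi(s_j)|\le(2+B)e^{-\kappa Z}.$$
Hence $|H(t_1)|\le2e^{-\kappa Z}+2B$. Since $2Z\le2^Z$, we have $2B\le\delta(4/\xi)^Z$. ∎

**Proof of Proposition 9.** We couple $a^k$ matrices so that each row takes at most $a^{k-1}$ values. Fixing $ka^{k-1}$ bits of information about those rows will produce about $\varepsilon a^k$ near-zeros.

*Parameters.* By Theorem 4, $|\Phi'|=O(1/\eta)$ on $J$. Choose a constant $c_1\in(0,\frac12]$ small enough that $\gamma=c_1\eta\varepsilon$ satisfies
$$\Phi(t_1+u)\ge\varepsilon/2\qquad\text{for }0\le u\le\gamma. \tag{4}$$
Put
$$\beta=\eta/2,\qquad a=\left\lceil\frac{4(k+3)}{\kappa\varepsilon}\right\rceil .$$

*The coupling.* Make the following random choices, denoted collectively by $\omega$.

1. Choose independent uniform thresholds $\zeta_i\in[0,1]$, and put $A_i=\{f_i>\zeta_i\}$.
2. Assign each column index independently to block $0$ with probability $1-\beta$, and to each of the blocks $1,\dots,k$ with probability $\beta/k$.
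3. Independently for each index in a block $j\ge1$, sample $y$ from the common $j$-th marginal. Then, for each $m\in\{0,\dots,a-1\}$, sample a column from $\mu_{t_1+\gamma ma^{-j}}$ conditioned on its $j$-th entry being $y$. Call this column *option $m$*.

For a parameter $s\in[0,1]$, fill block $0$ with independent columns from $\mu_s$. For $\ell\in\{0,\dots,a-1\}^k$, let $x^\ell$ be the matrix that uses these columns in block $0$ and option $\ell_j$ throughout block $j$.

The columns of $x^\ell$ are independent, with law $\mu_{(1-\beta)s+\beta t_1+u(\ell)}$, where
$$u(\ell)=\frac{\beta\gamma}{k}\sum_{j=1}^k\ell_ja^{-j}\in[0,\beta\gamma).$$
Consequently
$$\Pr\nolimits_s\big[x_i^\ell\in A_i\text{ for all }i\big]=\Phi\big((1-\beta)s+\beta t_1+u(\ell)\big). \tag{5}$$
The $a^k$ numbers $u(\ell)$ are pairwise at least $\xi:=\beta\gamma a^{-k}/k$ apart.

*Fixing the tables.* Let $T_i$ be the table $\ell\mapsto\mathbf 1[x_i^\ell\in A_i]$. The row $x_i^\ell$ does not depend on $\ell_i$. So $T=(T_1,\dots,T_k)$ takes at most $2^{ka^{k-1}}$ values. Let $W(T)$ be the set of $\ell$ at which all $k$ tables equal $1$.

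Take $s=t_1$. By (4) and (5), $\mathbb E|W(T)|\ge\varepsilon a^k/2$. Hence $|W(T)|\ge\varepsilon a^k/4$ with probability at least $\varepsilon/4$. There is therefore a fixed value $T^*$ with $|W(T^*)|\ge\varepsilon a^k/4$ such that the function $H(s)=\Pr_s[T=T^*]$ satisfies
$$H(t_1)\ge\frac\varepsilon4\,2^{-ka^{k-1}}. \tag{6}$$

The law of $\omega$ does not depend on $s$. For fixed $\omega$, the event $T_i=T_i^*$ depends only on row $i$ of block $0$. So $H$ is an average of polynomials covered by Theorem 4, and $|H|\le2$ on $U$.

*Many near-zeros.* For $\ell\in W(T^*)$, put
$$s_\ell=\frac{t_0-\beta t_1-u(\ell)}{1-\beta}.$$
Since $\gamma\le1/4$, we have $s_\ell\ge\eta-\eta/2-\eta/8\ge\eta/4$. Also $s_\ell\le(1-\eta)/(1-\eta/2)\le1-\eta/2$. So these points lie in $J$, and they are pairwise at least $\xi$ apart.

The event $T=T^*$ implies that $x_i^\ell\in A_i$ for all $i$. By (5),
$$0\le H(s_\ell)\le\Phi(t_0).$$

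Apply Lemma 10 to $Z=\lceil\varepsilon a^k/4\rceil$ of these points. The choice of $a$ gives $\kappa Z\ge(k+3)a^{k-1}$ and $a\ge20/\varepsilon$. Thus
$$2e^{-\kappa Z}\le2e^{-3a}\,2^{-ka^{k-1}}\le\frac\varepsilon8\,2^{-ka^{k-1}}.$$
Together with (6), this yields
$$\Phi(t_0)\ge\frac\varepsilon8\,2^{-ka^{k-1}}(\xi/4)^Z .$$

Since $a\le e^{O(1/\eta)}/\varepsilon$, the negative logarithm of the right side is at most $e^{O(1/\eta)}\varepsilon^{1-k}\log(2/\varepsilon)$. This is at most $e^{C/\eta}\varepsilon^{-k}$ for a suitable $C$. ∎

## 6. Proofs of the main results

**Proof of Theorem 3.** Suppose first that the supports are equal. Then the segment from $\nu$ to $\mu$ extends slightly past both ends within the distributions having the same marginals. Proposition 9 applies with $\eta$ depending only on $\mu$ and $\nu$, and gives the bound $\exp(-C\varepsilon^{-k})$.

In general, the inclusion of supports lets us choose $t_0\in(0,1)$ with $\mu\ge(1-t_0)\nu$. Put
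$$\mu_0=\nu,\qquad\mu_1=\frac{\mu-(1-t_0)\nu}{t_0}.$$
These distributions have the same marginals, $\mu=\mu_{t_0}$, and $\Phi(0)\ge\varepsilon$. We use the density Hales–Jewett theorem to move from the endpoint $0$ to an interior point.

Let $D=D_k(\varepsilon/2)$. Choose independent uniform thresholds $\zeta_i$ and put $A_i=\{f_i>\zeta_i\}$. Independently for each column index $j\in[n]$, choose

* a uniform class $c(j)\in[D]$;
* a column $Y_j^*\sim\mu$;
* for each $i\in[k]$, a column $Y_j^i\sim\nu$ conditioned on having the same $i$-th entry as $Y_j^*$.

Since the marginals agree, each $Y_j^i$ has law $\nu$. For $w\in([k]\cup\{*\})^D$, let $x^w$ be the matrix whose $j$-th column is $Y_j^{w_{c(j)}}$. If $w$ has $m$ stars, the columns of $x^w$ are independent with law
$$(1-m/D)\nu+(m/D)\mu=\mu_{t_0m/D}.$$

The random set
$$\mathcal A=\{w\in[k]^D:\ x_i^w\in A_i\text{ for all }i\}$$
has expected density $\Phi(0)\ge\varepsilon$. With probability at least $\varepsilon/2$, its density is at least $\varepsilon/2$, and then it contains a line. There are at most $(k+1)^D$ lines. So some fixed line, with template $w$ having $m\ge1$ stars, lies in $\mathcal A$ with probability at least
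$$\varepsilon'=\frac\varepsilon2(k+1)^{-D}.$$

Row $i$ of $x^w$ equals row $i$ of $x^{w(i)}$. Whenever this line lies in $\mathcal A$, we therefore have $x_i^w\in A_i$ for every $i$. Hence $\Phi(t_1)\ge\varepsilon'$ for $t_1=t_0m/D$.

Apply Proposition 9 with $\eta=\min(t_0,1-t_0)/D$. A single point contains no line, so $\varepsilon/2>k^{-D}$, and thus $\varepsilon'\ge e^{-O(D)}$. We obtain
$$\Lambda_\mu(f_1,\dots,f_k)=\Phi(t_0)\ge\exp(-\exp(CD)).\qquad∎$$

**Proof of Theorem 1.** Necessity was noted in the introduction. For sufficiency, let $\nu$ be the law of $(a,\dots,a)$ with $a\sim\pi$. It has the same marginals as $\mu$, and its support is contained in that of $\mu$. If $\mathbb Ef\ge\alpha$, then $\Lambda_\nu(f,\dots,f)=\mathbb Ef^k\ge\alpha^k$. Apply Theorem 3 with $\varepsilon=\alpha^k$. ∎

**Proof of Corollary 2.** Let $\mu$ be the law of $(x,x+d,\dots,x+(k-1)d)$ for independent uniform $x\in Z$ and $d\in S$. Its marginals are uniform. Since $0\in S$, every constant tuple has positive mass. Apply Theorem 1 to $f=\mathbf 1_A$. ∎
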